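# Higher-rank isotropic arithmetic groups are boundedly generated

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the bounded generation conjecture over number fields: an $S$-arithmetic subgroup of an isotropic, absolutely almost simple group of $S$-rank at least two is a product of finitely many cyclic subgroups. In particular this holds for every non-uniform irreducible lattice of higher rank. We deduce that in these $S$-arithmetic groups all words and conjugacy classes have finite width, and that the groups are strongly bounded.

## 1. Introduction

A group is *boundedly generated* if it is a product $\langle g_1\rangle\cdots\langle g_r\rangle$ of cyclic subgroups. Let $K$ be a number field, $S$ a finite set of places containing the archimedean ones, and $O$ the ring of $S$-integers. Let $G\subset \mathrm{SL}_d$ be an absolutely almost simple, simply connected $K$-group. **We assume throughout that $G$ is $K$-isotropic and that $\sum_{v\in S}\operatorname{rank}_{K_v}G\ge2$.**

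It has long been conjectured that $G(O)$ is then boundedly generated; see [AM1, AM2]. The main known cases are:

- $\mathrm{SL}_n$ for $n\ge3$ (Carter–Keller [CK]), and split and most quasi-split groups of $K$-rank at least two (Tavgen [Ta]);
- $\mathrm{SL}_2$ (Carter–Keller–Paige [Mo], Morgan–Rapinchuk–Sury [MRS]);
- spin groups of quadratic forms in at least five variables, if the Witt index is at least two or $S$ contains a finite place (Erovenko–Rapinchuk [ER]);
- $\mathrm{SL}_n$, $n\geq 3$, over certain orders in division algebras, if $S$ contains a finite place and all ramified places (Avni–Meiri [AM2]).

We prove the conjecture in general.

**Theorem A.** *Every $S$-arithmetic subgroup of $G(K)$ is boundedly generated.*

By Margulis' arithmeticity theorem, this covers every non-uniform irreducible lattice in a connected semisimple Lie group with finite centre, no compact factors and real rank at least two. Bounded generation fails for anisotropic groups [CRRZ] and in real rank one [Fu]. So an infinite $S$-arithmetic subgroup of an absolutely almost simple group over a number field is boundedly generated **if and only if** the group is isotropic and has $S$-rank at least two.

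For a $K$-subgroup $H\le G$ and a nonzero ideal $I\subset O$, put $H(I)=\{h\in H(K):h-1\in IM_d(O)\}$. Let $U^\pm$ be the unipotent radicals of two opposite minimal parabolic $K$-subgroups. The groups $U^\pm(I)$ generate a subgroup of finite index in $G(O)$, by Raghunathan [Ra] and Venkataramana [Ve]. We prove a bounded form of this, uniformly in $I$.

**Theorem B.** *There are $N,m$ such that, for every nonzero ideal $I$, the set $(U^+(I)U^-(I))^N$ contains a subgroup of index at most $m$ in some $G(J)$, $J\neq0$.*

Let $\Delta_k(\Gamma)$ be the supremum of the diameters of $\Gamma$ with respect to generating sets made of at most $k$ conjugacy classes. The group is *strongly bounded* if every $\Delta_k(\Gamma)$ is finite. This was known for Chevalley groups [KLM, Tr1, Tr2]. At the end of [Tr2], Trost asks about general isotropic arithmetic groups and about groups commensurable with Chevalley groups.

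**Theorem C.** *Let $\Gamma\subset G(K)$ be $S$-arithmetic.*

1. *There are $N',m'$, independent of $\Gamma$, such that for every noncentral $\gamma\in\Gamma$ the products of at most $N'$ conjugates of $\gamma^{\pm1}$ in $\Gamma$ include a subgroup of index at most $m'$ in some $G(J)$.*
2. *Every conjugation-invariant norm on $\Gamma$ is bounded, and every word has finite width in $\Gamma$.*
3. *There is $C_\Gamma$ such that $\Delta_k(\Gamma)\le C_\Gamma k$ for all $k$.*

Part 2 answers the non-uniform case of the question of Burger and Monod on commutator width (see [AM1]). Our constants are not explicit.

**Method.** Following Carter–Keller–Paige [Mo] and Avni–Meiri [AM1, AM2], we solve a congruence subgroup problem over an ultrapower of $O$. We borrow the use of units from Serre [Se] and Vaserstein [Va], and the idea of commuting local lifts from Prasad–Rapinchuk [PrR]. There are three main new steps.

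- The fibration method gives a bounded Kneser–Tits theorem with approximation (§3). This disposes of the bad places.
- The elementary subgroups define a group topology over the ultrapower, even in $K$-rank one (§5).
- The contribution of the good places reduces to Mennicke symbols over extensions of bounded degree (§7).

## 2. Notation and quoted results

Let $P^\pm=LU^\pm$ be the opposite minimal parabolics, where $L$ is the centralizer of a maximal split torus $A$. Let $\mathfrak g_\gamma$ denote the relative root spaces, and put $K_T=\prod_{v\in T}K_v$. For general facts on arithmetic groups see [PR].

**(F1)** By the graded Jacobson–Morozov theorem, each nonzero $X\in\mathfrak g_\gamma(K)$ gives a $K$-homomorphism $\mathrm{SL}_2\to G$. It sends the elementary matrices $e_+(s),e_-(s)$ to $\exp(sX),\exp(sX^-)$ with $X^-\in\mathfrak g_{-\gamma}$, and it restricts to $\gamma^\vee$ on the diagonal. In particular $[\operatorname{Lie}L,X]=\mathfrak g_\gamma$, so the $L$-conjugates of $X$ span $\mathfrak g_\gamma$.

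**(F2)** For a field $k\supset K$, let $G(k)^+$ be the group generated by $U^\pm(k)$. It contains all unipotent elements, and its proper normal subgroups are central. It equals $G(k)$ if $G_k$ is quasi-split or $k$ is a local field [PR, §7.2]. It is the $R$-equivalence class of $1$ in $G(k)$ [Gi, Théorème 7.2].

**(F3)** A torus $\mathcal T$ has a flasque resolution $1\to\mathcal S\to\mathcal Q\to\mathcal T\to1$ by tori split by its splitting field, with $\mathcal Q$ quasi-trivial. Over any extension $k$, the image of $\mathcal Q(k)$ is the $R$-equivalence class of $1$, and the cokernel has finite exponent [CS].

**(F4)** Let $Z$ be a smooth projective $K$-variety, and let $Z\to\mathbf P^n$ have generic fibre birational to a torsor under a torus. Suppose that the fibre over each codimension one point of $\mathbf A^n$ is *split*, that is, has a geometrically integral component of multiplicity one. Then $Z(K)$ is dense in the Brauer–Manin set of $Z$.

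Indeed, the case $n=0$ is due to Sansuc [Sa]. Harari's fibration theorem ([Ha1, Théorème 4.2.1], [Ha2, §3], with [GHS]) passes this density property from almost all fibres to the total space, for rationally connected fibrations over $\mathbf P^1$ that are split over $\mathbf A^1$. Induct on $n$ by projecting to one coordinate. The fibres of that projection are split because of the hypothesis at the generic points of hyperplanes.

**(F5)** For a field $k$ of characteristic zero, $H_2(\mathrm{SL}_2(k),\mathbb Z)$ is generated by Steinberg symbols [Moo]. If the cube $I^3k$ of the fundamental ideal of the Witt ring vanishes, this group is $K_2(k)$ [Su, §6], so the symbols are bimultiplicative and skew-symmetric. If $G_k$ is quasi-split, the highest root homomorphism $\mathrm{SL}_2(k)\to G(k)$ is surjective on $H_2$ (Deodhar [De, §2]).

**(F6)** For an ideal $J$ of a ring $B$, consider the unimodular pairs $(a,b)\equiv(1,0)\bmod J$. A *Mennicke symbol* is a group-valued function $[b/a]$ on these pairs that is multiplicative in $b$ and invariant under $b\mapsto b+xa$ ($x\in J$) and $a\mapsto a+xb$ ($x\in B$). If $B$ is an ultraproduct of rings of $S$-integers in number fields of degree $k$, the values of any Mennicke symbol generate a finite group, of order bounded in terms of $k$. This is the theorem of Carter–Keller–Paige [Mo, §3], whose hypotheses $\mathsf{SR}_{1\frac12}$, $\mathsf{Gen}$ and $\mathsf{Exp}$ are first order.

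## 3. Rational factorizations with approximation

Let $W_n=(U^+\times U^-)^n$, an affine space, and let $\varphi:W_n\to G$ be the product map.

**Lemma 3.1.** *For all large $n$:*

1. *$\varphi$ is smooth outside a closed subset of codimension at least two.*
2. *If $k$ is a completion of $K$, or an extension of $K$ over which $G$ is quasi-split, then each element of $G(k)$ is the image of a $k$-point at which $\varphi$ is smooth.*
3. *$\varphi(W_n(O_v))=G(O_v)$ for almost all $v$.*

*Proof.* For large $n$ the map is dominant, hence smooth at some $K$-point $w_*$. On $W_{2n}$ it is smooth at $(w,w')$ whenever it is smooth at $w$ or at $w'$. This gives (1). It also shows that any word becomes a smooth point after appending $w_*$ and its inverse word.

The fields over which $G$ is quasi-split form a class closed under ultraproducts. So (F2) gives a uniform bound on word length for these fields. The same argument bounds word length over almost all residue fields of $O$, and Hensel's lemma then gives (3).

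Finitely many completions remain. For these, the interiors of the sets $\varphi(W_n(K_v))$ exhaust $G(K_v)$, so compact sets have bounded length. The image of any $K_v$-homomorphism from $\mathrm{SL}_2$ has bounded length, by (F2) over an ultrapower of $K_v$. Hence so does a maximal $K_v$-split torus. The Cartan decomposition finishes the proof. ∎

**Proposition 3.2.** *There are $N$ and $r\in W_N(K)$ with $\varphi(r)=1$ and the following property. Let $T$ be a finite set of places and $\mathcal V$ a neighbourhood of $r$ in $W_N(K_T)$. Then every $g\in G(K)$ sufficiently close to $1$ in $G(K_T)$ lies in $\varphi(W_N(K)\cap\mathcal V)$.*

*Proof.* Let $\mathcal X$ be the variety of maximal tori of $G$; it is $K$-rational by Chevalley's theorem. Let $\mathcal T\to\mathcal X$ be the tautological torus and $\Pi$ its finite monodromy group. The natural map $\mathcal T\to G$ is an isomorphism over the regular semisimple locus $G^{rs}$.

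Take a flasque resolution $1\to\mathcal S\to\mathcal Q\to\mathcal T\to1$ given by $\Pi$-lattices, and let $Y\subset\mathcal Q$ be the preimage of $G^{rs}$. Then $Y$ is $K$-rational, and $f:Y\to G^{rs}$ is an $\mathcal S$-torsor.

The image under $f$ of the generic point of $Y$ is $R$-trivial in its torus. By (F2) there is therefore a rational map $\omega:Y\dashrightarrow W_{n'}$ with $\varphi\omega=f$. Fix $y_0\in Y(K)$ in its domain. Take $n$ as in Lemma 3.1, and so large that $f(y_0)\varphi(w_0)=1$ for some $w_0\in W_n(K)$ at which $\varphi$ is smooth. Write $W=W_n$. For $g\in G(K)$ put
$$Z=\{(y,w)\in Y\times W: f(y)\varphi(w)=g\}.$$
This is the pullback of $f$ along $\theta(w)=g\varphi(w)^{-1}$. It is a torsor under a torus over $W^0=\theta^{-1}(G^{rs})$. We show that $Z$ has rational points and satisfies weak approximation.

*Step 1. Let $D$ be a codimension one point of $W$, with completed local ring $k[[\pi]]$. Then the generic fibre of $Z\to W$ has a point over $k'((\pi))$ for some regular extension $k'/k$.*

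Let $x\in G(k[[\pi]])$ be given by $\theta$. Let $\mathcal T_x$ be its centralizer over $k((\pi))$, with cocharacter lattice $X_*$. By (F3) we must make $x$ $R$-trivial in $\mathcal T_x$.

The eigenvalues of $x$ are units, so $x$ has a Galois-invariant reduction $\bar x\in X_*\otimes\bar k^\times$. The map $\theta$ is smooth at $D$, and Steinberg's adjoint quotient map is flat. Hence the closure of $\bar x$ in the torus $X_*\otimes\mathbf G_m$ over $\bar K$ has codimension at most one. Inertia acts through the Weyl group and fixes $\bar x$. So it acts trivially or through a single reflection $s_a$.

Let $\mathcal T_+\subset\mathcal T_x$ be the subtorus given by the inertia-invariant cocharacters. It descends to $k$. In the reflection case $a^\vee$ is injective, because $G$ is simply connected. So the fixed group of $s_a$ is $\ker a=\mathcal T_+\cdot a^\vee(\pm1)$. In both cases we can therefore write
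$$x=\epsilon\,x_+x_1,$$
where $\epsilon$ is $1$ or $a^\vee(-1)$, $x_+\in\mathcal T_+(k)$, and $x_1$ has trivial reduction.

If $\epsilon\ne1$, it lies in a one-dimensional subtorus defined over $k((\pi))$. Such a torus is rational, so $\epsilon$ is $R$-trivial. The kernel of reduction is divisible, so $x_1$ is $R$-trivial by (F3). Finally, $x_+$ becomes $R$-trivial over the function field $k'$ of its fibre in a flasque resolution of $\mathcal T_+$. That fibre is geometrically integral. This proves Step 1.

On a smooth projective model of $Z$ over $\mathbf P^{\dim W}$, this point extends to $k'[[\pi]]$ and meets the fibre over $D$ in its smooth locus. So that fibre is split.

*Step 2. Every unramified Brauer class $b$ on $Z$ is constant.*

A smooth projective $\Pi$-invariant fan [CHS] gives a smooth projective fibrewise compactification $p:Z^c\to W^0$. Its geometric fibres are toric varieties. Thus $R^2p_*\mathbf G_m=0$, and $R^1p_*\mathbf G_m$ is given by a $\Pi$-lattice $\mathcal P$. The Leray spectral sequence gives an exact sequence, compatible with base change,
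$$\operatorname{Br}W^0\to\operatorname{Br}Z^c\to H^1(W^0,\mathcal P).$$

Let $K'$ be the function field of the variety of Borel subgroups of $G$, and put $\kappa=K'(G)$. Since $G_\kappa$ is quasi-split, Lemma 3.1 gives $s\in W^0(\kappa)$ such that $\theta(s)$ is the generic point of $G_{K'}$. The extension $\kappa/K(\mathcal X)$ is regular, so the monodromy at $s$ is all of $\Pi$. Consequently restriction to $s$ is an isomorphism
$$H^1(W^0,\mathcal P)=H^1(\Pi,\mathcal P)=H^1(\kappa,\mathcal P).$$

The function field of the fibre $Z^c_s$ is $K'(Y)$. The pullback of $b$ to this field is unramified over $K'$. It is therefore constant, since $Y$ is rational. So $b$ maps to zero in $H^1(\kappa,\mathcal P)$, and $b=p^*b_0$ for some $b_0\in\operatorname{Br}W^0$.

By Step 1, the residue of $b_0$ at each $D$ vanishes over a regular extension of the residue field. It therefore vanishes. Hence $b_0\in\operatorname{Br}W=\operatorname{Br}K$.

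*Step 3.* By Lemma 3.1, $Z$ has a point of the form $(y_0,w)$ over every completion. By Steps 1 and 2 and (F4), $Z(K)$ is dense in $Z(K_T)$.

If $g$ is close to $1$ in $G(K_T)$, the implicit function theorem gives a point of $Z(K_T)$ close to $(y_0,w_0)$. Approximate it by $(y,w)\in Z(K)$. Then $(\omega(y),w)$ is a word for $g$ close to $r=(\omega(y_0),w_0)$. ∎

## 4. The ultrapower

Fix a nonprincipal ultrafilter on $\mathbb N$ and write $*$ for ultrapowers. Put $F={}^*K$ and $R={}^*O$. Let $\mathbb A$ and $\hat R$ be the ultrapowers of the adeles outside $S$ and of $\prod_{v\notin S}O_v$.

Ideals are nonzero and internal, and sets of primes are internal. An ultraproduct of finite sets is called *hyperfinite*. Generated subgroups and finite index have their ordinary meanings. Statements about $K$ are transferred to $F$ by Łoś's theorem.

The sets $J\hat R$ define a ring topology on $\mathbb A$, in which $F$ is dense. We call it, and the topologies it induces on points of affine varieties, the *congruence topology*. Put
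$$E(I)=\langle U^+(I),U^-(I)\rangle\le G(R).$$
Our goal is the following.

**Proposition 4.1.** *For each ideal $I$ of $R$ there is $J$ such that $E(I)\cap G(J)$ has finite index in $G(J)$.*

This implies Theorem B by the next lemma.

**Lemma 4.2.** *Consider a family of symmetric subsets of $G(K)$ containing $1$. Suppose that for every ultraproduct $X$ of members of the family, $\langle X\rangle$ meets some $G(J)$ in a subgroup $\Lambda$ of finite index. Then each such $\Lambda$ is internal. Moreover, there are $N,m$ such that the $N$-th power of every member contains a subgroup of index at most $m$ in a principal congruence subgroup.*

*Proof.* Let $g_1=1,\dots,g_m$ represent $G(J)/\Lambda$. The internal sets $\bigcup_ig_i(X^N\cap G(J))$ increase to $G(J)$. By countable saturation one of them equals $G(J)$. Then $\Lambda=X^N\cap G(J)$.

If the last assertion failed, choose a member $X_n$ violating it for $N=m=n$. Applying the above to the ultraproduct of the $X_n$ contradicts Łoś's theorem. ∎

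**Lemma 4.3.** *Let $V$ be a unipotent $F$-group. Let $c_i:\mathbf A^1\to V$ be finitely many morphisms with $c_i(0)=1$, whose projections to $V/[V,V]$ are linear and span it. For every ideal $J$, the group generated by the sets $c_i(J)$ is open in $V(F)$, and its commutator subgroup is open in $[V,V](F)$. For every $F$-algebra $B$, the sets $c_i(B)$ generate $V(B)$.*

*Proof.* Fix $0\ne a\in J$. The curves $s\mapsto[c_{i_1}(s),[c_{i_2}(a),\dots,c_{i_j}(a)]]$ lie in the $j$-th term of the lower central series. They are linear in the $j$-th quotient and span it. Select a basis for each quotient. The ordered product of the selected curves is an isomorphism of varieties $\mathbf A^{\dim V}\to V$. Omitting the first layer gives an isomorphism onto $[V,V]$. These maps and their inverses are polynomial, hence continuous. ∎

## 5. The elementary topology

**Proposition 5.1.** *For every $g\in G(F)$ and every $I$ there is $J$ with $gE(J)g^{-1}\subset E(I)$.*

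### 5.1. Relative rank at least two

Fix a root $\gamma$ and put $\mathfrak m=\bigoplus_{\mu\notin\mathbb Q\gamma}\mathfrak g_\mu$. The remaining weight spaces normalize $\mathfrak m$. So $\mathfrak m+[\mathfrak m,\mathfrak m]$ is a nonzero ideal of $\mathfrak g$, and hence
$$\mathfrak g_\gamma=\sum_{\mu+\nu=\gamma,\ \mu,\nu\notin\mathbb Q\gamma}[\mathfrak g_\mu,\mathfrak g_\nu].\tag{1}$$

The elements $g$ for which the proposition holds for all $I$ form a monoid containing $L(F)$. So it suffices to treat $g\in\exp\mathfrak g_\beta(F)$. Put $\Delta=g^{-1}E(I)g$.

If $\mu\notin\mathbb Q\beta$, then $\mu$ and $\beta$ belong to a common positive system. By Lemma 4.3, $E(I)$ meets the corresponding unipotent group in an open subgroup. Thus for each $X\in\mathfrak g_\mu$ there is $J$ with $\exp(JX)\subset\Delta$. By (1) and Lemma 4.3, the same holds for roots proportional to $\beta$. By Lemma 4.3 again, $\Delta$ contains some $E(J)$.

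### 5.2. Arithmetic preparation for rank one

For $t\in\mathrm{GL}_d(O)$, call $s\in O\setminus\{0\}$ *$n$-admissible* if the order of $t$ modulo every power of $s$ is prime to $n$. Units are admissible, and so are products of admissible elements.

**Lemma 5.2.** *There is $m_0$ such that the following holds for every $m_0$-th power $t$ in $\mathrm{GL}_d(O)$, every $n\ge1$ and every nonzero ideal $J$.*

1. *Every invertible class modulo $J$ contains an $n$-admissible element.*
2. *There is $b\in O\setminus\{0\}$ such that, for every $z\in\mathbb Z$ and every unit $\epsilon\equiv1\bmod J$, the element $\epsilon bz$ is a sum of three differences of $n$-admissible elements of $1+J$.*

*Proof.* Put $k=[K:\mathbb Q]$ and $h(x)=\prod_{i=1}^{dk}(x^i-1)$. For $\nu\in\mathbb Z$ put
$$f_\nu(x)=h(x)\prod_{i=1}^{dk}(x^{ki}-\nu^i).$$
This is monic, of a degree $D$ independent of $\nu$. Let $m_0=D!\,((D+1)!)^D$.

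For each prime $\ell$ there is $x$ prime to $\ell$ with $v_\ell(f_\nu(x))\le v_\ell(m_0)$. For $\ell>D+1$, count roots modulo $\ell$. For smaller $\ell$, take the $D$-th finite difference along $1+\ell\mathbb Z$. So there is an invertible class $\rho$ modulo $nm_0$ on which this inequality holds for all $\ell\mid n$.

(1) Represent the given class by an algebraic integer $a$ prime to $nm_0(J\cap O_K)$, and take $\nu=N_{K/\mathbb Q}(a)$. Choose a rational prime $p\in\rho$ prime to $J$. By Dirichlet's theorem in $K$, choose a totally positive prime element $\varpi\in O_K$ with $p\varpi\equiv a\bmod nm_0(J\cap O_K)$.

Modulo $nm_0$, the integer $h(p)h(N\varpi)$ is a unit multiple of $f_\nu(p)$. Also, the order of a matrix modulo a power of $p$ or of $\varpi$ divides a power of the residue characteristic times $h(p)$ or $h(N\varpi)$ respectively. Thus $p$ and $\varpi$ are admissible, and so is $p\varpi$.

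(2) All primes in $\rho$ are admissible. Refine $\rho$ to an invertible class $r\bmod q$, where $q\in J$ is an even integer. By Vinogradov's theorem in progressions [Ay], every large integer congruent to $3r$ modulo $q$ is a sum of three primes in this class. Hence each $qz$ is a sum of three differences of such primes. By (1), choose an admissible $a$ with $ar\equiv1\bmod J$. Use the elements $\epsilon ap$, and take $b=aq$. ∎

### 5.3. Relative rank one

Let $\alpha$ be the simple root, $U=U^+$ and $\mathfrak v=\mathfrak g_\alpha$. The spaces $\mathfrak g_{\pm\alpha}$ and their brackets span an ideal of $\mathfrak g$. So $[\mathfrak v,\mathfrak v]=\mathfrak g_{2\alpha}$, which may be zero, and $U/[U,U]=\mathfrak v$.

A *good pair* $(t,\mathfrak w)$ consists of an $m_0$-th power $t$ in $L(O)$ and a nonzero $t$-stable $K$-subspace $\mathfrak w\subset\mathfrak v$ on which no eigenvalue of $t$ is a root of unity.

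Good pairs exist. The character group of $L$ over $K$ has rank one, say with generator $\chi$, and $L(O)$ is a lattice in the kernel of $\prod_{v\in S}|\chi|_v$ on $L(K_S)$. This kernel is noncompact because the $S$-rank is at least two. So $L(O)$ contains an element of infinite order. That element is semisimple, and $L$ acts on $\mathfrak v$ with finite kernel. This gives a good pair. Conjugating by $L(K)$ and taking powers, we see from (F1) that the spaces $\mathfrak w$ of good pairs span $\mathfrak v$.

Call the points of $(G/P^+)(F)$ *cusps*. A cusp $\xi$ has stabilizer $P_\xi$, and the unipotent radical $U_\xi(F)$ acts simply transitively on the other cusps. Write $\infty$ and $0$ for the cusps of $P^+$ and $P^-$.

For a subgroup $\Delta\le G(F)$, call $\xi$ *smooth for $\Delta$* if $\Delta$ contains an open subgroup of $U_\xi(F)$ and is normalized by an open subgroup of $P_\xi(F)$. Both $0$ and $\infty$ are smooth for $E(I)$. It suffices to show that all cusps are.

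**Lemma 5.3.** *Let $(t,\mathfrak w)$ be a good pair and $\tau=t^k$ with $k\in{}^*\mathbb Z$. If $0,\infty,\zeta$ are smooth for $\Delta$, then so is $\tau\zeta$.*

*Proof.* We may assume $\zeta\ne0,\infty$. Choose $J_0$ such that $\Delta$ contains $U^\pm(J_0)$ and $U_\zeta(J_0)$ and is normalized by $L(J_0)$. Let $n\in{}^*\mathbb N$ be the order of $t$ modulo $J_0$. Put $\Delta'=\tau^{-1}\Delta\tau\cap U_\zeta(F)$. We show that $\Delta'$ is open.

Write $\zeta=u\cdot0=v\cdot\infty$ with $u\in U^+(F)$ and $v\in U^-(F)$. Let $r\in U_\zeta(F)$ take $0$ to $\infty$. Let $\delta=\alpha^\vee/2$, a cocharacter of the adjoint group, and put $\delta'=v\delta v^{-1}$. Then $r\delta'r^{-1}=u\delta^{-1}u^{-1}$, since both fix $\zeta$ and $\infty$ and have weight one on $U_\zeta^{ab}$. Therefore
$$g_s:=\delta'(s)r\delta'(s)^{-1}r^{-1}=v_s\,\alpha^\vee(s)\,u_s,\tag{2}$$
where $v_s=v\delta(s)v^{-1}\delta(s)^{-1}\in U^-$ and $u_s=\delta(s)^{-1}u\delta(s)u^{-1}\in U^+$. The identity is immediate in the adjoint group. It lifts to $G$ because both sides equal $1$ at $s=1$.

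The curve $g_s$ lies in $U_\zeta$, is polynomial in $s$, and has image $(s-1)\bar r$ in $U_\zeta^{ab}$. The curves $u_s,v_s$ are polynomial in $s^{-1}$ and equal $1$ at $s=1$. So there is $e$ such that, for all $s\in R\setminus\{0\}$ close enough to $1$,
$$g_s\in U_\zeta(J_0),\qquad u_s^{\pm1},\,v_s^{\pm1}\in1+s^{-e}J_0M_d(R).$$

Suppose in addition that $s$ is $n$-admissible. Then $\tau=\tau''\tau'$ for internal powers $\tau',\tau''$ of $t$ with $\tau'\equiv1\bmod s^{2e}$ and $\tau''\equiv1\bmod J_0$. Since $\tau'$ commutes with $\alpha^\vee(s)$, (2) gives
$$\tau'g_s\tau'^{-1}\in U^-(J_0)\,g_s\,U^+(J_0)\subset\Delta.\tag{3}$$
As $\tau''$ normalizes $\Delta$, we get $g_s\in\Delta'$.

Next we vary the direction $\bar r$. For $x\in U(J_0)$ with $x\cdot0\ne\zeta$, apply the above to $x^{-1}\zeta$ and conjugate by $x\in\tau^{-1}\Delta\tau$. This replaces $r$ by the element $r_x\in U_\zeta(F)$ taking $x\cdot0$ to $\infty$. The map $x\mapsto r_x$ is birational, and $U(J_0)$ is Zariski dense in $U$ even after restriction of scalars to ${}^*\mathbb Q$. Hence finitely many of the resulting vectors $\bar r_i$ span $U_\zeta^{ab}(F)$ over ${}^*\mathbb Q$.

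Fix any ideal $J$. We have shown that there is $J_1$ such that the image of $\Delta'\cap G(J)$ in $U_\zeta^{ab}(F)$ contains $(s-1)\bar r_i$ for all $i$ and all admissible $s\in1+J_1$. By Lemma 5.2(2), this image contains
$$\epsilon b\sum_i{}^*\mathbb Z\,\bar r_i$$
for all units $\epsilon\equiv1\bmod J_1$. The sum contains a full ${}^*O_K$-lattice, and these units supply arbitrary denominators at the finite places of $S$. So the image is open.

Taking commutators, we find that $\Delta'$ contains $[U_\zeta,U_\zeta](J)$ for some $J$. Applying the previous paragraph to this $J$ shows that $\Delta'$ is open.

Thus $\Delta\cap U_{\tau\zeta}(F)$ is open. The normalizer condition follows from the decomposition $P_{\tau\zeta}=U_{\tau\zeta}\rtimes(P_{\tau\zeta}\cap P_\infty)$. ∎

**Lemma 5.4.** *Let $(t,\mathfrak w)$ be a good pair, $\Lambda$ a full $O$-lattice in $\mathfrak w$, $w\in\mathfrak w(K)$, and $I$ a nonzero ideal of $O$. There are $0\ne X\in\mathfrak w(K)$ and integers $k$ and $n\ne0$ with*
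$$\exp(nX^-)\in U^-(I),\qquad (t^k-1)X/n\in w+\Lambda.$$

*Proof.* Choose a finite set $\mathcal P$ of rational primes such that $w\in\Lambda_v$ outside the set $T$ of primes of $O$ above $\mathcal P$. After replacing $t$ by a power, $\log_vt$ is defined on $\mathfrak w\otimes K_v$ for $v\in T$. It is invertible, since no eigenvalue of $t$ is a root of unity. By weak approximation choose $X\ne0$ with $(\log_vt)X\in w+\Lambda_v$ for $v\in T$.

Choose $n_0\ge1$ with $\exp(n_0X^-)\in U^-(I)$. Choose $k_0\ge1$ such that $(t^k-1)X/n_0\in\Lambda_v$ for all $v\notin S\cup T$ and all $k\in k_0\mathbb Z$.

Let $n=n_0\prod_{p\in\mathcal P}p^j$ with $j$ large. Choose $k\in k_0\mathbb Z$ with $k/n$ close to $1$ in $\mathbb Q_p$ for all $p\in\mathcal P$. Then $(t^k-1)X/n$ is close to $(\log_vt)X$ for $v\in T$, and it lies in $\Lambda_v$ at the other primes. ∎

*Proof of Proposition 5.1 in rank one.* Let $\mathcal Z$ be the set of cusps smooth for $E(I)$, and let $V$ be its stabilizer in $U(F)$. Then $V\supset U(I)$.

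If $u\in U(F)$ and $u\cdot0\in\mathcal Z$, then Lemma 5.3 for $u^{-1}E(I)u$ shows that $ut^ku^{-1}$ stabilizes $\mathcal Z$ for all $k\in{}^*\mathbb Z$. So does $t^k$. Hence $[t^k,u]\in V$.

By (F1), $\exp(X/n)\cdot0=\exp(nX^-)\cdot\infty$. This cusp lies in $\mathcal Z$ whenever $\exp(nX^-)\in U^-(I)$. In that case the image of $V$ in $\mathfrak v(F)$ contains $(t^k-1)X/n$.

By the transfer of Lemma 5.4, the image of $V$ contains $\mathfrak w(F)$. These spaces span $\mathfrak v(F)$, so $V=U(F)$. Every cusp is therefore smooth. ∎

## 6. Centrality

By Proposition 5.1, the groups $E(I)$ form a basis at $1$ of a group topology on $G(F)$. It is finer than the congruence topology. Let $\hat G$ be the completion for the two-sided uniformity. The closure $\hat E(I)$ of $E(I)$ is open, and $\hat E(I)\cap G(F)=E(I)$.

The inclusions of $U^\pm(F)$ extend to continuous homomorphisms $\sigma:U^\pm(\mathbb A)\to\hat G$. The same holds for the unipotent group of any positive system, compatibly on root groups.

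Let $\tilde G$ be the abstract group generated by $\sigma U^\pm(\mathbb A)$. It contains $G(F)^+$. The natural map from $\hat G$ to the completion of $G(\mathbb A)$ restricts to a homomorphism $\pi:\tilde G\to G(\mathbb A)$ with $\pi\sigma=\mathrm{id}$. Put $C=\ker\pi$.

For a set $T$ of primes, write $\mathbb A=\mathbb A_T\times\mathbb A^T$. Let $\tilde G_T$ and $\tilde G^T$ be generated by $\sigma U^\pm(\mathbb A_T)$ and $\sigma U^\pm(\mathbb A^T)$ respectively, and put $C_T=C\cap\tilde G_T$.

**Lemma 6.1.** *If $T_1\cap T_2=\emptyset$, then $\tilde G_{T_1}$ and $\tilde G_{T_2}$ commute.*

*Proof.* By continuity we may assume that $T_1$ and $T_2$ are hyperfinite.

In relative rank at least two, two nonproportional roots lie in a common positive system. So their root elements supported on $T_1$ and $T_2$ commute. Formula (1) and Lemma 4.3 extend this to proportional roots.

In rank one, take a good pair $(t,\mathfrak w)$ and $0\ne X\in\mathfrak w(K)$. Let $\iota:\mathrm{SL}_2\to G$ be given by (F1). Put $H=\iota\,\mathrm{SL}_2(F)$ and
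$$C_H=\bigcap_J\overline{\iota\,\mathrm{SL}_2(R,J)}\subset\hat G,$$
where $\mathrm{SL}_2(R,J)$ is the principal congruence subgroup. The group $H$ normalizes $C_H$.

*The element $t$ centralizes $C_H$.* Fix $E=E(I)$; it is normalized by all internal powers of $t$. Let $J$ be a sufficiently small proper ideal, and let
$$g=\iota\begin{pmatrix}a&b\\c&a_1\end{pmatrix}=\exp\big(\tfrac caX^-\big)\,\alpha^\vee(a)\,\exp\big(\tfrac baX\big)\in\iota\,\mathrm{SL}_2(R,J).$$
As in (3), there is a fixed $e$ such that each internal power of $t$ congruent to $1$ modulo $a^{2e}$ fixes the double coset $EgE$ under conjugation. Let $n$ be the order of $t$ modulo $a^{2e}$.

If $b=0$, then $n=1$. Otherwise, right multiplication by $\exp(JX^-)\subset E$ changes $a$ arbitrarily modulo $bJ$. By Lemma 5.2(1) we can make it $n$-admissible. So two powers of $t$ with coprime exponents fix $EgE$, and hence $t$ does.

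For $z\in C_H$ this gives $tzt^{-1}\in\hat E(I)z\hat E(I)$ for all $I$. Thus $tzt^{-1}=z$.

*The group $H$ centralizes $C_H$.* Let $V$ be the centralizer of $C_H$ in $U(F)$. It contains $[t,\exp X]$ and is normalized by $t$ and $\alpha^\vee(2)$. Its image in $\mathfrak v(F)$ contains $\mathbb Z[t](t-1)X$. Since $t-1$ is invertible on $\mathfrak w(K)$, the image contains $jX$ for some positive integer $j$.

Take $y\in V$ with image $jX$. The element $\alpha^\vee(2)$ acts by $4$ on $\mathfrak g_\alpha$ and by $16$ on $\mathfrak g_{2\alpha}$. Hence
$$y^{16}\,\alpha^\vee(2)y^{-1}\alpha^\vee(2)^{-1}=\exp(12jX)\in V.$$
So the centralizer of $C_H$ in $H$ is a noncentral normal subgroup. It is therefore all of $H$.

*Conclusion.* Put $x_+(a)=\sigma\exp(aX)$ and $x_-(b)=\sigma\exp(bX^-)$. A word in these elements that is trivial in $\mathrm{SL}_2(\mathbb A)$ lies in $C_H$, so it commutes with all of them. Thus for $a\in\mathbb A_{T_1}$ and $b\in\mathbb A_{T_2}$, the commutator $z(a,b)=[x_+(a),x_-(b)]$ is additive in $a$. Conjugating by a word for $\mathrm{diag}(2,1/2)$ supported on $T_1$ gives $z(4a,b)=z(a,b)$. Hence $z$ is identically $1$.

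Now conjugate by $L(F)$. Since $L$ is unirational, the closure of $L(F)$ in $L(\mathbb A_{T_1})\times L(\mathbb A_{T_2})$ contains a neighbourhood of $1$. Therefore $\sigma\exp(a\ell_1X)$ and $\sigma\exp(b\ell_2X^-)$ commute for all independently chosen $\ell_1,\ell_2$ near $1$. By (F1), these elements generate $\sigma U^+(\mathbb A_{T_1})$ and $\sigma U^-(\mathbb A_{T_2})$. Interchanging $T_1$ and $T_2$ completes the proof. ∎

Consequently every word $z$ in the generators of $\tilde G$ splits as a product $z_Tz^T$ of commuting words. As $T$ increases through hyperfinite sets, $z^T$ tends to $1$.

**Proposition 6.2.** *$C$ is central in $\tilde G$.*

*Proof.* It suffices to treat $z\in C_T$ with $T$ hyperfinite and nonempty. Such a $z$ commutes with $\tilde G^T$.

Approximate the letters of $z$ at $T$ by elements of $U^\pm(F)$. Their product $\gamma\in G(F)$ satisfies $\gamma_T\to z$, and its image in $G(\mathbb A_T)$ tends to $1$. So eventually $\gamma=v\ell u$ with $v\in U^-(F)$, $\ell\in L(F)$ and $u\in U^+(F)$, all tending to $1$ at $T$. For $x\in U^+(\mathbb A_T)$, Lemma 6.1 gives
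$$\gamma_T\sigma(x)\gamma_T^{-1}=\gamma\sigma(x)\gamma^{-1}=\sigma(v_T)\,\sigma(\ell uxu^{-1}\ell^{-1})\,\sigma(v_T)^{-1}\longrightarrow\sigma(x).$$
So $z$ commutes with $\sigma(x)$. The argument for $U^-$ is symmetric. ∎

## 7. The good places

Fix a finite set $T_0$ of primes of $O$ outside which $G$ is quasi-split and Lemma 3.1(3) holds. Put $C'=C\cap\tilde G^{T_0}$. Fix $I$ and write $\hat E=\hat E(I)$.

**Proposition 7.1.** *The group $C'/(C'\cap\hat E)$ is finite.*

Any finite subset of this quotient comes from a single $C_T$, with $T$ hyperfinite and disjoint from $T_0$. So it suffices to bound the order of the image of $C_T$ independently of $T$.

**Lemma 7.2.** *Let $T$ be a finite set of primes of $O$ disjoint from $T_0$. There are a field $M\supset K$ with $[M:K]\le\dim G$ and a homomorphism $\psi:\operatorname{Res}_{M/K}\mathrm{SL}_2\to G$ with the following properties. It maps the upper and lower unipotent groups into $U^+$ and $U^-$. Each $v\in T$ has a place $w$ above it such that $M_w=K_v$ and the $w$-factor of $\psi$ is a highest root homomorphism for $G_{K_v}$.*

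*Proof.* Let $\beta$ be the highest relative root and take $0\ne X\in\mathfrak g_\beta(K)$. By Tits' construction [Ti], $\mathfrak g_\beta$ is a Jordan algebra with unit $X$ and product $a\circ b=\frac12[[a,X^-],b]$. For each $z$ in it, the associative subalgebra $M=K[z]$ gives an embedding $\mathfrak{sl}_2(M)\to\mathfrak g$, and hence a homomorphism $\psi$.

The quadratic Jordan operator of $y$ is a nonzero multiple of $(\operatorname{ad}y)^2(\operatorname{ad}X^-)^2$. By (F1) it is invertible for $y\neq0$. For $y\in M$ it acts on $M$ as multiplication by $y^2$. So $M$ is a field.

For $v\in T$, take a highest root vector $e_v\in\mathfrak g_\beta\otimes K_v$ for a Borel $K_v$-subgroup contained in $P^+$. Then $(\operatorname{ad}e_v)^2\mathfrak g=K_ve_v$. The square $e_v\circ e_v$ is a nonzero multiple of $e_v$ provided $e_v$ and $X^-$ are not orthogonal for the Killing form. By (F1), conjugation by $L(K_v)$ achieves this. After scaling, $e_v$ is idempotent.

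Choose $z\in\mathfrak g_\beta(K)$ close to every $e_v$. The iteration $z\mapsto3z^2-2z^3$ converges in $M\otimes K_v$ to an idempotent $e'_v$ close to $e_v$. Nearby homomorphisms from $\mathfrak{sl}_2$ are conjugate, so $e'_v$ also defines a highest root homomorphism. Its quadratic operator has rank one. Therefore $e'_v(M\otimes K_v)=K_ve'_v$, and this factor defines $w$. ∎

Now let $T$ be hyperfinite and disjoint from $T_0$, and transfer Lemma 7.2. Write $R_M,\hat R_M,\mathbb A_M$ for the rings attached to the internal field $M$. For $b\in\mathbb A_M$ and ideles $a,a'$, put
$$x_\pm(b)=\sigma\psi(e_\pm(b)),\qquad w(a)=x_+(a)x_-(-a^{-1})x_+(a),$$
$$h(a)=w(a)w(-1),\qquad c(a,a')=h(a)h(a')h(aa')^{-1}\in C.$$

In a central extension, commuting perfect subgroups have commuting preimages. So these elements commute when their parameters have disjoint supports, and $c$ splits as a product over any finite partition of the primes of $M$.

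Conjugation by the rational element $\psi(\mathrm{diag}(2,1/2))$ shows that $x_\pm(b)=[h(2)^{\pm1},x_\pm(b/3)]$. A commutator in a central extension depends only on the images of its entries. Hence the $x_\pm(b)$ are the canonical lifts of the elementary matrices, and they satisfy Steinberg's relations
$$w(a)x_\pm(b)w(a)^{-1}=x_\mp(-a^{\mp2}b).\tag{4}$$
Moreover $c$ is continuous. It is trivial on $M^\times\times M^\times$, since there it is computed inside $G(F)$.

**Lemma 7.3.** *The function $c$ is bimultiplicative and skew-symmetric, and its values generate a group containing $C_T$.*

*Proof.* Let $B$ be a hyperfinite product of nonarchimedean completions. It is a quotient of a product of $p$-adic fields. So each residue field $B/\mathfrak m$ is an ultraproduct of $p$-adic fields. Five-dimensional quadratic forms over it are isotropic, so $I^3(B/\mathfrak m)=0$. Also $B/\mathfrak m$ is the direct limit of the rings $eB$, over idempotents $e\notin\mathfrak m$.

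The functor $H_2(\mathrm{SL}_2(-))$ commutes with these limits. It takes finite products of the rings $eB$ to direct sums, because the groups involved are perfect. By compactness of $\operatorname{Spec}B$, identities between symbols and generation by symbols pass from the residue fields to $B$. So (F5) gives both for $H_2(\mathrm{SL}_2(B))$. This proves the first assertion for hyperfinite supports, and continuity gives it in general.

Now take $B=\mathbb A_T$. By Lemma 3.1, $\tilde G_T\to G(B)$ is onto. The group $\tilde G_T$ is perfect. Indeed, the element $\prod_{\gamma>0}\gamma^\vee(2)\in G(K)^+$ acts on it by an inner automorphism, by Lemma 6.1, and scales each root space by a rational number other than $1$. Hence $C_T$ is the image of $H_2(G(B))$.

The places $w$ of Lemma 7.2 identify $B$ with a factor of $\mathbb A_M$ and give a homomorphism $\mathrm{SL}_2(B)\to G(B)$. Over each residue field of $B$, the group $G$ is quasi-split and this is a highest root homomorphism. By (F5) and the same localization argument, it is surjective on $H_2$. So $C_T$ is generated by values of $c$. ∎

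*Proof of Proposition 7.1.* Let $\bar c$ be $c$ modulo $C\cap\hat E$. It is locally constant. In this proof, a *unit* is an element of $\hat R_M^\times$.

Choose a nonzero, noninvertible $j\in R_M$ such that $\hat E$ contains $x_\pm(j\hat R_M)$ and contains $h(u)$ for all units $u\equiv1\bmod j$. Put $J=j^2R_M$. Then
$$\bar c(u,u')=1\quad\text{for units }u,u'\equiv1\bmod j.\tag{5}$$

Suppose that $a$ and $u=1+ab$ are ideles. Relation (4) gives
$$x_+(a)=x_-(1/a)w(a)x_-(1/a),\qquad x_-(u/a)=x_+(a/u)w(-a/u)x_+(a/u).$$
Combining these with (4), we obtain
$$x_+(a)x_-(b)=x_-(b/u)\,h(a)h(a/u)^{-1}\,x_+(a/u).$$
If $a,b\in j\hat R_M$ and $u$ is a unit, it follows that $\bar c(u,a/u)=1$. By (5), $\bar c(u,a)=1$. Applying this to each factor of $a=j\cdot(a/j)$, we get
$$\bar c(u,a)=1\quad\text{for every idele }a\in J\hat R_M\text{ and every unit }u\equiv1\bmod a.\tag{6}$$

For a set $\Sigma$ of primes, let $b_\Sigma$ equal $b$ on $\Sigma$ and $1$ elsewhere. Write $(a)$ for the set of primes dividing $a$. For a unimodular pair $(a,b)\equiv(1,0)\bmod J$ in $R_M$, define
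$$[b/a]=\bar c(b_{(a)},a).$$

This is multiplicative in $b$. Changing $b$ modulo $aJ$ multiplies $b_{(a)}$ by a unit $u\equiv1\bmod aj^2$. By (6), $\bar c(u,aj^2)=\bar c(u,j^2)=1$, so the value is unchanged.

For $b\ne0$, split the relation $c(b,a)=1$ over $(a)$, $(b)$ and the remaining primes. The last factor is trivial by (5). Hence $[b/a]=\bar c(a_{(b)},b)$. By (6), this depends only on $a$ modulo $b$. So $[b/a]$ is a Mennicke symbol.

It remains to show that its values generate all values $\bar c(x,y)$. By continuity we may take $x,y$ supported on a hyperfinite set $\Sigma\supset(j)$. Approximate them on $\Sigma$ by $a,b\in M^\times$ that are integral and coprime outside $\Sigma$. The relation $c(a,b)=1$ and (5) express $\bar c(x,y)$ through two values $\bar c(u,z)$ of the following kind: $u$ and $z$ are supported on a hyperfinite set $\Sigma'$ disjoint from $(j)$, $u$ is a unit, and $z$ has positive valuation throughout $\Sigma'$.

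For such a pair, choose $a'\in1+J$ close to $z$ on $\Sigma'$. Then choose $b'\in J$ close to $u$ on $\Sigma'$ and close to $1$ at the other primes dividing $a'$. This gives $\bar c(u,z)=[b'/a']$.

By Lemma 7.3 and (F6), the image of $C_T$ has order bounded in terms of $[K:\mathbb Q]\dim G$. ∎

## 8. Proofs of Theorems A and B

*Proof of Proposition 4.1.* Let $T$ consist of $T_0$ and the primes dividing $I$. Let $r$ be the word of Proposition 3.2. In $\tilde G$ we have $r_Tr^T=1$, so $r_T=(r^T)^{-1}\in C'$.

By the transfer of Proposition 3.2 and the continuity of $\sigma$, there is $J$ such that every $g\in G(J)$ is given by a word in $U^\pm(F)$ whose $T$-part satisfies $g_T\in r_T\hat E$.

The element $\pi(g^T)$ is integral. By Lemma 3.1(3) it equals $\pi(e)$ for some $e\in\tilde G^T$ with integral letters. Since $T$ contains the primes dividing $I$, we have $e\in\hat E$. Also $g^Te^{-1}\in C'$.

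The group $C'$ centralizes $E(I)$, and hence $\hat E$. So $g=g_Tg^T$ lies in the group $C'\hat E$. By Proposition 7.1, $\hat E$ has finite index in this group. Since $\hat E\cap G(F)=E(I)$, the proposition follows. ∎

Lemma 4.2, applied to the sets $U^+(I)\cup U^-(I)$, now proves **Theorem B**.

*Proof of Theorem A.* The groups $U^\pm(O_K)$ are finitely generated and nilpotent, hence boundedly generated. Evaluate a strictly dominant cocharacter of $A$ at a suitable $S$-unit to obtain $a\in A(O)$ that contracts $U^+$ at every finite place of $S$. Then
$$U^\pm(O)\subset\langle a\rangle\, U^\pm(O_K)\,\langle a\rangle.$$
By Theorem B, a finite product of cyclic subgroups of $G(O)$ contains a subgroup of finite index. So $G(O)$ is boundedly generated. This property is invariant under commensurability. ∎

## 9. Proof of Theorem C

**Part 1.** Let $\Lambda\le G(R)$ be internal and of hyperfinite index. Then $\Lambda$ contains some $E(I)$. We claim that $[\Lambda,\Lambda]$ does too.

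In relative rank at least two, this follows from (1) and Lemma 4.3. In rank one, for each good pair $(t,\mathfrak w)$ the group $\Lambda$ contains an internal power $\tau\neq1$ of $t$. Apply Lemma 4.3 to the curves $[\tau,\exp(sX)]$ with $X\in\mathfrak w$, using finitely many good pairs. Argue symmetrically for $U^-$. This proves the claim.

By Proposition 4.1 and Lemma 4.2, every $E(I)$ contains an internal subgroup of hyperfinite index in $G(R)$. By induction, every term of the derived series of $\Lambda$ contains some $E(I)$.

Now take an ultraproduct of pairs $(\Gamma,\gamma)$ as in the theorem. Let $\Delta$ be the group generated by the $\Gamma$-conjugates of $\gamma$, and choose $I$ with $E(I)\subset\Gamma$. The Zariski closure of $\Delta$ is normal in $G$ and noncentral, so it is $G$. Hence some $\delta\in\Delta$ conjugates $U^+$ to an opposite group.

The group $\Delta U^+(I)$ contains $U^+(I)$ and $\delta U^+(I)\delta^{-1}$. It therefore contains a $G(F)$-conjugate of some $E(I')$. By Proposition 5.1 it contains some $E(I'')$, and hence a group $\Lambda$ as above.

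The quotient $\Delta U^+(I)/\Delta$ is nilpotent. So $\Delta$ contains a term of the derived series of $\Lambda$, and hence some $E(J)$. Proposition 4.1 and Lemma 4.2 give Part 1.

**Part 2.** By Part 1, a conjugation-invariant norm is bounded on a subgroup of finite index, and hence on $\Gamma$. A nontrivial word takes a noncentral value, because $\Gamma$ contains a nonabelian free group. Its set of values is conjugation invariant, so Part 1 gives finite width.

**Part 3.** By strong approximation, the congruence closure of $\Gamma$ has the form
$$\bar\Gamma=\bar\Gamma_T\times\prod_{v\notin S\cup T}G(O_v),$$
with $T$ finite and $\bar\Gamma_T$ compact open. For an element $x$ and a group $\Omega$, put
$$D(x,\Omega)=\{hxh^{-1}\,h'x^{-1}h'^{-1}:h,h'\in\Omega\}.$$

After enlarging $T$, there is $c$ such that
$$D(x,G(O_v))^c=G(O_v)$$
whenever $v\notin S\cup T$ and $x\in G(O_v)$ is noncentral modulo $v$. To see this, work over an ultraproduct $k$ of distinct residue fields. By (F2), $D(x,G(k))$ generates $G(k)$ for noncentral $x$. As in Lemma 3.1, every element is then represented by a smooth point of one of the product maps. Łoś's theorem gives a uniform length for almost all $v$, and Hensel's lemma lifts the representation to $O_v$.

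For $v\in T$, let $\Gamma_v$ be the projection of $\bar\Gamma$ to $G(K_v)$. Fix a proper open normal subgroup $N_v$ of $\Gamma_v$ containing $\Gamma_v\cap Z(G)$. For $x\in\Gamma_v\setminus N_v$, some power of $D(x,\bar\Gamma\cap G(K_v))$ contains a neighbourhood of $1$. By the implicit function theorem, the power and the neighbourhood can be chosen locally uniformly in $x$. By compactness they can be chosen independently of $x$. Increase $c$ accordingly.

Let $X$ normally generate $\Gamma$, with $|X|\le k$. Let $B(r)$ be the ball of radius $r$ for the associated conjugation-invariant word norm. For each $v\notin S$, some $x\in X$ satisfies the relevant condition above. Partition the primes among the elements of $X$ accordingly, and use conjugating elements supported on each part. This shows that the closure of $B(2ck)$ contains an open subgroup $\Omega_0\le\bar\Gamma$ independent of $X$. Hence
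$$\Gamma\cap\Omega_0\subset B(2ck)\,(\Gamma\cap G(J))\quad\text{for every }J.$$

By Part 1, $B(N')$ contains a subgroup of index at most $m'$ in some $G(J)$. So $\Gamma$ is covered by $q=m'[\Gamma:\Gamma\cap\Omega_0]$ left translates of $B=B(2ck+N')$.

Two elements of one translate are at distance at most $2$ in the word metric of $B$. There cannot then be elements of each of the $B$-lengths $0,3,\dots,3q$. Therefore
$$\Delta_k(\Gamma)\le3q\,(2ck+N').\qquad∎$$
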